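\documentclass[12pt,a4paper]{amsart}
\usepackage[centering]{geometry}
\usepackage{amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{conj}{Conjecture}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{example}{Example}[section]
\newcommand{\C}{\mathbb C}
\newcommand{\Ch}{\widehat{\mathbb C}}
\newcommand{\D}{\mathbb D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\Hdim}{\operatorname{H{.}dim}}
\newcommand{\Cdim}{\dim_{\mathbb C}}
\newcommand{\topdim}{\dim_{\mathrm{top}}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Mod}{\operatorname{mod}}

\title{Boundaries of hyperbolic components in algebraic families}
\author{Claude}
\date{Autonomous unpublished manuscript}

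\begin{document}

\begin{abstract}
Milnor conjectured that the boundary of a hyperbolic component, in an algebraic family of rational maps, is a fractal as soon as it contains a map without indifferent cycles. This was known for certain components in certain spaces of polynomials.

We prove the conjecture in general. For every hyperbolic component $\cH$ of every irreducible algebraic family $\cF$, either all maps on $\partial\cH$ have an indifferent cycle and $\partial\cH$ is semi-algebraic, or
$$\Hdim(\partial\cH)>2\Cdim(\cF)-1\geq\topdim(\partial\cH).$$
A local form of this inequality holds in all holomorphic families.

The proof uses neither a parameterization of $\cH$ nor transversality. A length--area argument carries the repellers accessible from an attracting basin to the boundary of a prescribed component in parameter space.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

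\section{Introduction}

A rational map of degree $d\geq2$ is \emph{hyperbolic} when each of its critical orbits converges to an attracting cycle. The hyperbolic maps of a holomorphic family form an open set, whose connected components are the \emph{hyperbolic components}. Their boundaries lie in the bifurcation locus, which is empty or has full Hausdorff dimension by the work of Shishikura \cite{Sh}, Tan Lei \cite{Tan} and McMullen \cite{McM}. These theorems do not tell us how large the boundary of one given component is. Already for $z^2+c$, the bounded components have piecewise analytic boundaries, whereas the boundary of the unbounded one has dimension two.

By a \emph{holomorphic family} we mean a holomorphic map $\lambda\mapsto f_\lambda$ from a reduced irreducible complex space $\cF$ of positive dimension to the space $\mathrm{Rat}_d$ of rational maps of degree $d$. The family is \emph{algebraic} if $\cF$ is a quasi-projective variety and the map is a morphism. This includes every irreducible subvariety of positive dimension in $\mathrm{Rat}_d$ or in a space of polynomials, with or without marked critical points. Boundaries are taken in $\cF$, and Hausdorff dimension is computed in local embeddings.

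Let $\cH$ be a hyperbolic component in an algebraic family. Milnor \cite{Mil} proved that $\partial\cH$ is semi-algebraic when each attracting basin contains a single grand orbit class of critical points. Following \cite{CWY}, we call $\cH$ \emph{exceptional} if every map on $\partial\cH$ has an indifferent cycle. Milnor predicted that all other boundaries are fractal; see \cite[Conjecture 2(b)]{Mil} and \cite[Conjecture 1.2]{CWY}.

\begin{conj}[Milnor]\label{conj}
A hyperbolic component $\cH$ that is not exceptional satisfies $\Hdim(\partial\cH)>\topdim(\partial\cH)$.
\end{conj}

Two classes of polynomial components have been treated. Cao, Wang and Yin \cite{CWY} considered capture components in families defined by periodic critical relations. They showed that $\partial\cH$ is a topological sphere, and that its Hausdorff dimension is $2\Cdim(\cH)-2$ plus the largest dimension of the relevant basin boundaries. Gao, Wang and Wang \cite{GWW} considered the full space of polynomials of degree $d$. They showed that every bounded component which is not of disjoint type has a boundary of dimension $2d-2$.

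Both proofs start from a model of $\cH$, extend it to all or part of the boundary, and control the critical orbits there. No such model is available in an arbitrary subvariety. The component need not be a cell, and several critical points may bifurcate together along its boundary. The boundary maps may have recurrent critical points and disconnected Julia sets.

\subsection{Main results}

Our first theorem proves Conjecture \ref{conj} and describes the remaining case.

\begin{theorem}\label{main}
Let $\cH$ be a hyperbolic component in an algebraic family $\cF$ of rational maps.
\begin{enumerate}
\item If $\cH$ is not exceptional, then
$$\Hdim(\partial\cH)>2\Cdim(\cF)-1\geq\topdim(\partial\cH).$$
\item If $\cH$ is exceptional, then $\cH$ and $\partial\cH$ are semi-algebraic.
\end{enumerate}
\end{theorem}

The two dimensions agree for a nonempty semi-algebraic set. So every nonempty boundary is either semi-algebraic or fractal, and never both.

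The second theorem locates the fractal part. Call $\lambda_0\in\partial\cH$ \emph{neutral} if there are $\lambda_j\to\lambda_0$ in $\cH$ and attracting cycles of $f_{\lambda_j}$ whose multipliers tend to $1$ in modulus. The attracting cycles have bounded periods on $\cH$, so a neutral boundary map has an indifferent cycle.

\begin{theorem}\label{local}
Let $\cH$ be a hyperbolic component in a holomorphic family $\cF$. If $\lambda_0\in\partial\cH$ is not neutral, then every neighborhood $\cN$ of $\lambda_0$ satisfies
$$\Hdim(\partial\cH\cap\cN)>2\Cdim(\cF)-1.$$
\end{theorem}

\begin{example}
Suppose that all attracting cycles of the maps in $\cH$ are superattracting. Then no boundary point is neutral, and every nonempty open subset of $\partial\cH$ is fractal. This applies to the adjacent, bitransitive and capture components in Milnor's curves $\mathcal S_p$ of cubic polynomials and $\mathrm{Per}_p(0)$ of quadratic rational maps. It also applies to the components of Newton maps of polynomials with simple roots in which all critical orbits converge to roots.
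\end{example}

Both theorems come from a statement about a single orbit, with no assumption on the other critical points. For the immediate basin $U$ of an attracting fixed point, let $\delta(U)$ be its \emph{accessible dimension}. This is the supremum of the dimensions of the Cantor repellers in $\partial U$ that can be reached from $U$ along a self-similar tree (Definition \ref{system}).

\begin{theorem}\label{orbit}
Let $(f_\lambda)$ be a holomorphic family over a complex manifold $\Lambda$. Let $\alpha,a:\Lambda\to\Ch$ be holomorphic, with $\alpha(\lambda)$ an attracting fixed point of $f_\lambda$. Let $W$ be a union of connected components of
$$\Omega=\{\lambda\in\Lambda;\ f_\lambda^n(a(\lambda))\to\alpha(\lambda)\},$$
and let $\cN$ be a neighborhood of a point $\lambda_0\in\partial W$.
\begin{enumerate}
\item If $U$ is the immediate basin of $\alpha(\lambda_0)$, then
$$\Hdim(\partial W\cap\cN)\geq2\Cdim(\Lambda)-2+\delta(U).$$
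\item If $a(\lambda)$ is a critical point of $f_\lambda$ for all $\lambda$, then
$$\Hdim(\partial W\cap\cN)>2\Cdim(\Lambda)-1.$$
\end{enumerate}
\end{theorem}

The first bound cannot be improved in general. For the boundary maps studied in \cite{CWY}, one has $\delta(U)=\Hdim(\partial U)$ by \cite[\S9]{CWY} and Proposition \ref{growth} below. The bound then gives the lower half of their dimension formula. We do not prove an upper bound for arbitrary families. The second assertion needs a critical point, as $f_\lambda(z)=z^2$, $a(\lambda)=\lambda$ shows.

\subsection{Outline of the proof and novelty}

The dynamical plane is studied in \S\S\ref{prelim}--\ref{multiply} and the parameter space in \S\S\ref{transfer}--\ref{conjecture}. The outcome of the first part is the following.

\begin{proposition}\label{trichotomy}
Let $U$ be the immediate basin of an attracting fixed point of a rational map. Then $\delta(U)>0$, and at least one of the following holds:
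\begin{enumerate}
\item $\delta(U)>1$;
\item $U$ is a round disk or the complement of a circular arc;
\item $\Ch\setminus U$ is totally disconnected.
\end{enumerate}
\end{proposition}

This belongs to a line of work begun by Zdunik \cite{Z90} for connected polynomial Julia sets. Przytycki \cite{P06} found repellers of dimension greater than one on the boundaries of simply connected basins. Przytycki and Zdunik \cite{PZ} treated disconnected polynomial Julia sets, and Gao and Xu \cite{GX} have recently treated connected rational Julia sets. We need repellers together with their accesses, and for basins of any connectivity.

In \S\ref{simply} we follow the strategy of \cite{P06,PRS}, and extract repellers from large Poincar\'e sums by means of a geometric coding tree. The deep input there is the law of the iterated logarithm of Przytycki, Urba\'nski and Zdunik. In \S\ref{multiply} we use puzzle pieces in the manner of Branner and Hubbard \cite{BH}. The idea of adding extra inverse branches to those that follow a continuum is taken from \cite{PZ}. Our argument does not require the continuum to be periodic.

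The main new step is in \S\ref{transfer}. Holomorphic motions transfer repellers to parameter space, as in \cite{Sh,Tan,CWY,GWW}. The difficulty is to place the resulting parameters on the boundary of the \emph{given} component. We lift the whole tree of accesses, starting from a very short segment in $W$. The paths through the tree form a family of definite modulus, while the lifts that travel far form a family of small modulus. Hence some path lifts completely, and it carries a copy of the repeller to $\partial W$. This length--area comparison is in the spirit of Gross's star theorem.

In \S\ref{critical} we show that, for a critical point, the second and third cases of Proposition \ref{trichotomy} cannot fill an open part of $\partial W$. In \S\ref{conjecture} we observe that $\cH$ is cut out by a single critical orbit near suitable boundary points, and we finish the proofs.

\section{Preliminaries}\label{prelim}

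We write $\D(z,r)$ for the open disk of center $z$ and radius $r$, and $\D=\D(0,1)$. The letter $C$ denotes positive constants that may change from line to line.

\subsection{Basins and Poincar\'e sums}

Until the end of \S\ref{multiply}, $f$ is a rational map of degree $d\geq2$ with an attracting or superattracting fixed point at $\infty$, and $U$ is the Fatou component containing $\infty$. The map $f:U\to U$ is proper, of some degree $k\geq2$.

Let $\mathrm{PC}$ be the union of the forward orbits of the critical values. Its part in $U$ consists of finitely many orbits converging to $\infty$. Fix a large $R$ such that the circle $|z|=R$ misses $\mathrm{PC}$, and such that
$$D_\infty=\{|z|\geq R\}\cup\{\infty\}$$
lies in $U$ and is mapped into its own interior. Then $f^{-1}(\overline{\D(0,R)})$ is a compact subset of $\D(0,R)$. Let $M\geq2$ bound both $|f'|$ and the Lipschitz constant of $f$ on this set.

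The set $G=U\setminus(D_\infty\cup\mathrm{PC})$ is a domain with $f^{-1}(G)\cap U\subset G$, and $f^n:f^{-n}(G)\cap U\to G$ is a covering of degree $k^n$. For $x\in G$ and $t>0$, put
$$Z_n(x,t)=\sum_{y\in U,\ f^n(y)=x}|(f^n)'(y)|^{-t}.$$

We use Koebe's distortion theorem in the following form. If $O\subset\C$ is a domain, $x\in O$, and $z,z'$ range over a compact subset of $O$, then
\begin{equation}\label{koebe}
C^{-1}|\varphi'(x)||z-z'|\leq|\varphi(z)-\varphi(z')|\leq C|\varphi'(x)||z-z'|
\end{equation}
for all univalent $\varphi:O\to\C$, with $C$ independent of $\varphi$. Applied along chains of disks, it shows that the sums $Z_n(x,t)$, for $x$ in a compact subset of $G$, are comparable uniformly in $n$.

\subsection{Accessible systems}

\begin{definition}\label{system}
An \emph{accessible system} consists of a bounded Jordan domain $B$ and a finite family of at least two branches $\varphi_i$ of inverse iterates of $f$, univalent near $\overline B$, such that:
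\begin{itemize}
\item[(S1)] the sets $\varphi_i(\overline B)$ are pairwise disjoint and contained in $B$;
\item[(S2)] for some $z_0\in B$, the point $z_0$ and all the points $\varphi_i(z_0)$ lie in one component of $B\cap U$.
\end{itemize}
For a word $w=i_1\cdots i_n$, put $|w|=n$ and $\varphi_w=\varphi_{i_1}\circ\cdots\circ\varphi_{i_n}$. The \emph{limit set} is $X=\bigcap_n\bigcup_{|w|=n}\varphi_w(\overline B)$. We define $\delta(U)$ as the supremum of $\Hdim(X)$ over all accessible systems. For an attracting fixed point other than $\infty$, we first conjugate by a M\"obius map.
\end{definition}

The maps $\varphi_i$ contract the hyperbolic metric of $B$ uniformly, so $X$ is a Cantor set. Each point of $X$ returns to $B$ infinitely often, so it is not attracted to $\infty$.

\begin{lemma}\label{mass}
If $|\varphi_i(z)-\varphi_i(z')|\geq b_i|z-z'|$ on $\overline B$, with $b_i>0$ and $\sum b_i^t>1$, then $\Hdim(X)>t$.
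\end{lemma}

\begin{proof}
Each $b_i$ is less than $1$. Choose $s>t$ with $\sum b_i^s=1$, and give $\varphi_w(X)$ the mass $b_w^s$, where $b_w=b_{i_1}\cdots b_{i_n}$. A subset of $X$ whose addresses have longest common prefix $w$ has diameter at least $b_w/C$ and mass at most $b_w^s$. The mass distribution principle gives $\Hdim(X)\geq s$.
\end{proof}

\subsection{Quasiregular maps}

By S{\l}odkowski's theorem \cite{Sl}, a holomorphic motion over $\D(0,r)$, based at $0$, extends to a holomorphic motion $(h_\lambda)$ of $\Ch$. The Beltrami coefficient $\mu_\lambda$ of $h_\lambda$ is holomorphic in $\lambda$, with $\|\mu_\lambda\|_\infty\leq|\lambda|/r$. The next lemma goes back to Douady and Hubbard \cite{DH}.

\begin{lemma}\label{qr}
Suppose that all $h_\lambda$ are the identity outside a fixed bounded set, and let $x:\D(0,r)\to\Ch$ be holomorphic. For $s<r$, the map $g(\lambda)=h_\lambda^{-1}(x(\lambda))$ is constant or $K$-quasiregular on $\D(0,s)$, where $K=(r+s)/(r-s)$.
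\end{lemma}

\begin{proof}
If the motion is smooth, differentiating $h_\lambda(g(\lambda))=x(\lambda)$ with respect to $\bar\lambda$ gives $|g_{\bar\lambda}|\leq(s/r)|g_\lambda|$. In general, convolve $\mu_\lambda$ with a smooth kernel in the variable $z$, and take the solutions of the Beltrami equation of the form $z+O(1/z)$. The resulting maps converge locally uniformly to $g$, and a limit of $K$-quasiregular maps is $K$-quasiregular or constant.
\end{proof}

A nonconstant $K$-quasiregular map $g$ is a $K$-quasiconformal homeomorphism followed by a holomorphic map \cite{AIM}. In particular, it is locally H\"older with exponent $1/K$. A path can be lifted under $g$, from any preimage of its initial point, until either the path ends or the lift leaves a prescribed compact set. We also use \emph{Poletsky's inequality} \cite[Theorem II.8.1]{Ri}: every family $\Gamma$ of paths in the domain of $g$ satisfies
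\begin{equation}\label{poletsky}
\Mod g(\Gamma)\leq K\Mod\Gamma.
\end{equation}
Here $\Mod\Gamma$ is the infimum of $\iint\rho^2$ over the Borel metrics $\rho\geq0$ that give length at least $1$ to all locally rectifiable paths in $\Gamma$.

\section{Poincar\'e sums and simply connected basins}\label{simply}

Our first task is to build accessible systems from Poincar\'e sums. Fix $x\in G$ and write $Z_n(t)=Z_n(x,t)$.

\begin{proposition}\label{growth}
Let $0<t\leq2$. If $\limsup_{n\to\infty}\log Z_n(t)/\log n=\infty$, then $\delta(U)>t$. In particular, $\delta(U)>0$.
\end{proposition}

The last assertion follows from the first, because $Z_n(t)\geq k^nM^{-nt}$.

\subsection{The coding tree}

Let $x_1,\dots,x_k$ be the preimages of $x$ in $U$, and join $x$ to $x_i$ by a path $\gamma_i$ in $G$. Put $x_\emptyset=x$. For a word $w$ of length $n$ in the letters $1,\dots,k$, let $\gamma_{wi}$ be the lift of $\gamma_i$ under $f^n$ that starts at $x_w$, and let $x_{wi}$ be its endpoint. By induction, $w\mapsto x_w$ is a bijection from the words of length $n$ onto $f^{-n}(x)\cap U$, and $f(x_{iw})=x_w$. As $|w|\to\infty$, the points $x_w$ leave every compact subset of $U$, and so approach the Julia set $J(f)$.

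Put $r_w=|(f^{|w|})'(x_w)|^{-1}$. Koebe's theorem gives
\begin{equation}\label{tree}
\diam\gamma_{wi}\leq Cr_w,\qquad r_{wi}\geq r_w/C,\qquad\sum_{|w|=n}r_w^2\leq C.
\end{equation}
The last estimate holds because the pullbacks under $f^n$ of a small disk about $x$ are disjoint subsets of $\D(0,R)$. We also have $r_{iw}\geq r_w/M$.

\begin{lemma}\label{spread}
There is $\beta>0$ such that, for all large $m$, a set of diameter at most $4\cdot2^{-m/4}$ contains at most $e^{-\beta m}k^m$ of the points $x_u$ with $|u|=m$.
\end{lemma}

\begin{proof}
Let $F$ be a nonempty set of such points, with diameter at most $4\cdot2^{-m/4}$. Put $j=\lfloor m/(8\log_2M)\rfloor\leq m/8$. For $i\leq j$, the set $f^i(F)$ has diameter at most $4\cdot2^{-m/8}$, and its distance from $J(f)$ tends to zero with $1/m$.

Choose $p$ with $d^{(2d-2)/p}\leq3/2$. No critical point in $J(f)$ is periodic. Hence there is $\eta>0$ such that two visits of an orbit to $\D(c,\eta)$, for a critical point $c\in J(f)$, are more than $p$ iterates apart.

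Fix $y\in F$. For large $m$, the map $f$ is injective on $f^i(F)$ unless $f^i(y)$ lies in one of these disks. This happens for at most $(2d-2)(j/p+1)$ values of $i<j$. Thus $f^j$ is at most $d^{2d-2}(3/2)^j$-to-one on $F$. Since $f^j(F)$ has at most $k^{m-j}$ points, we get $\#F\leq d^{2d-2}(3/4)^jk^m$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{growth}]
Let $n$ be large, and put $m=\lceil A\log n\rceil$ and $\varrho=2^{-m/4}$. Here $A$ is a fixed constant, so large that $ne^{-\beta m}\to0$ and $n2^{-m/6}\to0$.

{\bf Step 1.} Choose a word $u$ of length $m$ uniformly at random. Independently, choose a word $v$ of length $n$ with probability $r_v^t/Z_n(t)$. Let $L(u,v)$ be the sum of $r_w$ over the prefixes $w$ of $uvu$ with $|w|\geq m$.

For fixed $v$, the prefixes of a given length at least $m$ are distinct for distinct $u$. By \eqref{tree} and the Cauchy--Schwarz inequality,
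$$k^{-m}\sum_uL(u,v)\leq C(n+m+1)k^{-m/2}\leq Cn2^{-m/2}.$$
So the probability that $L(u,v)>2^{-m/3}$ tends to zero. The map $f^{n+m}$ has at most $(2d-2)(n+m)$ critical values. By Lemma \ref{spread}, the probability that $\D(x_u,2\varrho)$ contains one of them also tends to zero.

We can therefore fix $u$ such that $\D(x_u,2\varrho)$ contains no critical value of $f^{n+m}$, and such that $\mathcal V=\{v;\ L(u,v)\leq2^{-m/3}\}$ satisfies
$$\sum_{v\in\mathcal V}r_v^t\geq Z_n(t)/2.$$
For $v\in\mathcal V$, the edges of the tree join $x_u$ to $x_{uvu}$ inside $U\cap\D(x_u,\varrho/4)$. Indeed, their total diameter is at most $C2^{-m/3}$.

{\bf Step 2.} For $v\in\mathcal V$, let $\varphi_v$ be the branch of $f^{-(n+m)}$ on $\D(x_u,2\varrho)$ that sends $x_u$ to $x_{uvu}$. Put $d_v=|\varphi_v'(x_u)|$. By \eqref{tree},
$$d_v=r_{uvu}/r_u\geq C^{-1}(CM)^{-m}r_v\geq n^{-A_1}r_v,$$
with $A_1$ independent of $n$. The branches have disjoint images in $\D(0,R)$. Comparing areas gives $\sum d_v^2\leq C\varrho^{-2}$. Since $t\leq2$, the words with $d_v>1/16$ contribute at most $C\varrho^{-2}\leq n^{A_2}$ to $\sum d_v^t$, with $A_2$ independent of $n$. We discard them. The remaining words satisfy
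\begin{equation}\label{large}
\sum d_v^t\geq\tfrac12n^{-2A_1}Z_n(t)-n^{A_2}.
\end{equation}

Let $B=\D(x_u,\varrho)$. For a remaining word, Koebe's theorem puts $\varphi_v(\overline B)$ within distance $4\varrho d_v\leq\varrho/4$ of $x_{uvu}$. So (S1) holds, and (S2) holds with $z_0=x_u$ by Step 1. By hypothesis, the right side of \eqref{large} is unbounded as $n$ varies. The constant in \eqref{koebe} for $\overline B\subset\D(x_u,2\varrho)$ is absolute. Hence Lemma \ref{mass} applies for a suitable $n$.
\end{proof}

\subsection{Simply connected basins}

We use the following known result. The law of the iterated logarithm is due to Przytycki, Urba\'nski and Zdunik \cite{PUZ,Z91}; see \cite[Theorem 9.2]{P18}. It holds unless $\partial U$ is an analytic Jordan curve or arc, and in that case $\partial U$ is a circle or a circular arc by \cite[Lemma 9.1]{Br}.

\begin{theorem}\label{lil}
Suppose that $U$ is simply connected and that $\partial U$ is neither a circle nor a circular arc. Let $\Psi:\D\to U$ be a Riemann map. There is $c>0$ such that, for almost every $\zeta\in\partial\D$,
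$$\limsup_{r\to1}\frac{\log|\Psi'(r\zeta)|}{\sqrt{\log\frac1{1-r}\,\log\log\log\frac1{1-r}}}=c.$$
\end{theorem}

\begin{proposition}\label{sc}
Under the hypotheses of Theorem \ref{lil}, we have $\delta(U)>1$.
\end{proposition}

\begin{proof}
Otherwise Proposition \ref{growth} gives $Z_n(1)\leq C(n+1)^A$ for some $A>0$. Normalize $\Psi(0)=\infty$. Then $g=\Psi^{-1}\circ f\circ\Psi$ is a Blaschke product of degree $k$ that fixes $0$, so $|g'|>1$ on $\partial\D$. Choose $r_0<1$ and $\theta>1$ such that
$$\Psi(z)\in G\quad\text{and}\quad1-|g(z)|\geq\theta(1-|z|)\qquad\text{for }r_0\leq|z|<1.$$

Let $O_0=\{z\in\D;\ |z|>r_0\geq|g(z)|\}$ and $O_n=g^{-n}(O_0)$. These sets partition the annulus $r_0<|z|<1$. With $\ell(z)=1+\log\frac1{1-|z|}$, we have $n+1\leq C\ell(z)$ on $O_n$.

The inverse branches of $g^n$ exist on disks of a fixed radius about the points of $O_0$. The Schwarz--Pick lemma therefore gives $(1-|z|)^{-1}\leq C|(g^n)'(z)|$ on $O_n$. Changing variables by $w=g^n(z)$, we obtain
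$$\iint_{O_n}\frac{|\Psi'(z)|}{1-|z|}\leq C\iint_{O_0}|\Psi'(w)|\,Z_n(\Psi(w),1)\leq C(n+1)^A.$$
It follows that $|\Psi'(z)|\ell(z)^{-A-2}(1-|z|)^{-1}$ is integrable on the annulus, and hence on almost every radius. By Koebe's theorem, $|\Psi'|$ varies by a bounded factor on radial segments of hyperbolic length one. So $|\Psi'(r\zeta)|\leq C(\zeta)\ell(r)^{A+2}$ for almost every $\zeta$. This contradicts Theorem \ref{lil}.
\end{proof}

\section{Multiply connected basins}\label{multiply}

The goal of this section is the following statement, which completes the dynamical part.

\begin{proposition}\label{mc}
If $\Ch\setminus U$ is disconnected but not totally disconnected, then $\delta(U)>1$.
\end{proposition}

\subsection{Pieces and ends}

The components of the sets $f^{-n}(\operatorname{int}D_\infty)$ that contain $\infty$ increase to $U$. Let $U_0$ be one of them, so large that it contains $D_\infty$ and all the poles, critical points and points of $\mathrm{PC}$ that lie in $U$. Put $U_n=f^{-n}(U_0)\cap U$. Each component of $U_n$ contains a pole of $f$ in $U$ when $n\geq1$, so $U_n$ is connected by induction. It is bounded by finitely many disjoint analytic Jordan curves, and $\overline{U_n}\subset U_{n+1}$.

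A \emph{piece of depth $n$} is a component of $\Ch\setminus\overline{U_n}$ that is not contained in $U$. It is a bounded Jordan domain with boundary in $U$, so its intersection with $U$ is connected. Two pieces are nested or disjoint. An \emph{end} is a component $E$ of $\Ch\setminus U$. It is the intersection of the pieces $P_0(E)\Supset P_1(E)\Supset\cdots$ that contain it, and every nested sequence of pieces defines an end.

The map $f:U\setminus\overline{U_{n+1}}\to U\setminus\overline{U_n}$ is a finite unbranched covering. Hence each piece $P$ of positive depth determines a piece $\sigma P$, of depth one less, such that $f:P\cap U\to\sigma P\cap U$ is a covering of degree at most $d$ and $f(\partial P)=\partial(\sigma P)$. The map $\sigma$ preserves inclusions, so it acts on ends. Note that $f(P)$ may be larger than $\sigma P$, because $P$ may contain other preimages of $U$. However,
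\begin{equation}\label{conformal}
\text{if $P$ contains no critical point, then $f:P\to\sigma P$ is conformal.}
\end{equation}
Indeed, the component of $f^{-1}(\sigma P)$ that contains $P\cap U$ lies in $P$. It is an unbranched cover of a disk, so it is a disk. It contains a collar of $\partial P$, so it equals $P$.

\begin{lemma}\label{exact}
For every piece $P$ there is $N\geq1$ such that every piece $Q$ has the form $\sigma^NP'$ for a piece $P'\subset P$.
\end{lemma}

\begin{proof}
Let $j$ be the depth of $P$, and choose $N>j$ with $f^N(\overline{U_j})\subset D_\infty$. Since $P\cap U$ is not relatively compact in $U$, it meets a component $V$ of $f^{-N}(U\setminus D_\infty)$. This component lies in $U$ and misses $\overline{U_j}$, so $V\subset P$. Moreover, $f^N(V)=U\setminus D_\infty$. Take $y\in V$ with $f^N(y)\in Q$, and let $P'$ be the piece containing $y$ whose depth exceeds that of $Q$ by $N$.
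\end{proof}

\begin{lemma}\label{point}
If an end is a single point $p$, then $\sigma\{p\}=\{f(p)\}$. If moreover $p$ has period $q$, then $p$ is repelling, and $f^q:P_{j+q}(p)\to P_j(p)$ is conformal for all large $j$.
\end{lemma}

\begin{proof}
The curves $\partial P_j(p)$ shrink to $p$, so their images shrink to $f(p)$. This proves the first assertion. Since $p\in\partial U\subset J(f)$, a cycle through $p$ contains no critical point. Hence the deep pieces around it contain none. Now apply \eqref{conformal} and the Schwarz lemma.
\end{proof}

Given an end $E$, call a piece \emph{visited} if it contains $\sigma^nE$ for some $n\geq0$. The image under $\sigma$ of a visited piece is visited.

\begin{lemma}\label{unvisited}
Under the hypothesis of Proposition \ref{mc}, there is an end $E$, not a point, for which some piece is unvisited.
\end{lemma}

\begin{proof}
There are two disjoint pieces. By Lemma \ref{exact}, every piece then contains two disjoint pieces, so there are infinitely many ends.

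The same lemma gives pieces $P^1\subset P^0$ with $\sigma^NP^1=P^0$. Pulling back repeatedly gives pieces $P^{i+1}\subset P^i$ with $\sigma^NP^{i+1}=P^i$. Their intersection is a periodic end. If it is not a point, we take it as $E$, since its orbit is finite.

Suppose then that this end is a point $p$, of period $q$. Fix $j$ so large that the conclusion of Lemma \ref{point} holds from depth $j$ on. Let $E$ be any end that visits all the pieces $P_l(p)$. We show that $E$ is a point, which proves the lemma.

Take $l=j+iq$, and let $n$ be minimal with $\sigma^nE\subset P_l(p)$. The pieces $Q_s=P_{l+n-s}(\sigma^sE)$, for $0\leq s\leq n$, are pairwise disjoint. Indeed, if $Q_s\subset Q_{s'}$ with $s<s'$, then applying $\sigma^{n-s'}$ contradicts the minimality of $n$. So at most $2d-2$ of them contain critical points. By \eqref{conformal} and Lemma \ref{point}, the covering
$$f^{n+iq}:P_{l+n}(E)\cap U\to P_j(p)\cap U$$
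has degree at most $d^{2d-2}$. Pull back a fixed collar of $\partial P_j(p)$ contained in $P_j(p)\cap U_{j+1}$. This gives an annulus in $U_{l+n+1}\setminus\overline{U_{l+n}}$ that surrounds $E$ and has modulus bounded below independently of $i$. Letting $i\to\infty$, we get infinitely many disjoint annuli of this kind. By Gr\"otzsch's inequality, $E$ is a point.
\end{proof}

\subsection{Proof of Proposition \ref{mc}}

\begin{proof}
Let $E$ be given by Lemma \ref{unvisited}.

{\bf Step 1: univalent branches.} For a critical point outside $U$, either all the pieces containing it are visited, or all the sufficiently deep ones are unvisited. Choose a depth $j$ that is sufficiently deep for every critical point of the second kind. Then an unvisited piece contained in a visited piece of depth $j$ contains no critical point.

Some piece $P$ of depth $j$ contains $\sigma^nE$ for all $n$ in an infinite set $\mathcal I$. By Lemma \ref{exact}, $P$ contains an unvisited piece $T$, of depth $l>j$. We thin out $\mathcal I$ so that its elements differ by at least $l$.

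For $n\in\mathcal I$, consider the pieces $T'\subset P_{n+j}(E)$ with $\sigma^nT'=T$. For $s<n$, the piece $\sigma^sT'$ is unvisited and lies in the visited piece $P_j(\sigma^sE)$. By \eqref{conformal}, $f^n:T'\to T$ is conformal. Also, $T'$ has depth $n+l$ and does not contain $E$, so it is disjoint from $P_{n+l}(E)$. Therefore all the pieces $T'$, for all $n\in\mathcal I$, are pairwise disjoint. Enumerate them as $T'_i$, and let $\psi_i:T\to T_i'$ be the corresponding inverse branches.

{\bf Step 2: their total size is infinite.} Fix $x\in T\cap U$. Each $z\in\partial P$ can be joined to $x$ by a path in $\overline P\cap U$ covered by a bounded number of disks whose doubles lie in $G$. Lifting this path matches the preimages of $z$ under $f^n$ on $\partial P_{n+j}(E)$ with those of $x$ in $P_{n+j}(E)\cap U$. By Koebe's theorem, matched derivatives are comparable. Integrating over $z\in\partial P$ gives, for $n\in\mathcal I$,
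$$\diam E\leq\operatorname{length}\partial P_{n+j}(E)\leq C\sum_{y\in P_{n+j}(E)\cap U,\ f^n(y)=x}|(f^n)'(y)|^{-1}.$$
Each such $y$ lies in one of the pieces $T'$ belonging to $n$. Since $\diam E>0$ and $\mathcal I$ is infinite, $\sum_i|\psi_i'(x)|=\infty$.

{\bf Step 3: returning to $T$.} Choose a piece $B\Subset T$. By Lemma \ref{exact}, there are $N$ and pieces $T_i''\subset B$ with $\sigma^NT_i''=T_i'$. For each $s\leq N$, the pieces $\sigma^sT_i''$ are pairwise disjoint, since otherwise two of the $T_i'$ would be nested. So \eqref{conformal} shows that $f^N:T_i''\to T_i'$ is conformal for all but finitely many $i$. For these $i$, put
$$\varphi_i=(f^N|_{T_i''})^{-1}\circ\psi_i:T\to T_i''.$$
These branches have disjoint images in $B$, and they map $T\cap U$ into $U$. As $B\cap U$ is connected, every finite family of at least two of them is an accessible system on $B$. Finally, $|\varphi_i'(x)|\geq M^{-N}|\psi_i'(x)|$, so $\sum|\varphi_i'(x)|=\infty$. By \eqref{koebe} and Lemma \ref{mass}, some finite family has a limit set of dimension greater than one.
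\end{proof}

Proposition \ref{trichotomy} now follows from Propositions \ref{growth}, \ref{sc} and \ref{mc}.

\section{Transfer inequality}\label{transfer}

We turn to parameter space. In this section and in \S\ref{onedim}, the parameter $\lambda$ ranges over a disk, and $\infty$ is an attracting fixed point of every $f_\lambda$, with immediate basin $U_\lambda$. For a holomorphic marked point $a(\lambda)$, put
$$x_n(\lambda)=f_\lambda^n(a(\lambda)),\qquad\Omega=\{\lambda;\ x_n(\lambda)\to\infty\}.$$
Let $W$ be a union of components of the open set $\Omega$. Then $\partial W=\overline W\setminus\Omega$, and a connected subset of $\Omega$ that meets $W$ lies in $W$.

\begin{proposition}[Transfer inequality]\label{lift}
Let $\cN$ be a neighborhood of $\lambda_0\in\partial W$, and put $U=U_{\lambda_0}$.
\begin{enumerate}
\item We have $\Hdim(\partial W\cap\cN)\geq\delta(U)$.
\item If $\Ch\setminus U$ is totally disconnected, there is a Jordan domain $\Delta\Subset\cN$ with $\partial\Delta\subset W$ and $\Delta\cap\partial W\neq\emptyset$.
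\end{enumerate}
\end{proposition}

\begin{proof}
Assume $\lambda_0=0$. Fix an accessible system $(B,\varphi_i,z_0)$ for $f_0$, with limit set $X$. Enlarge $R$ so that $\overline B\subset\D(0,R)$. Choose $r>0$ with $\D(0,r)\Subset\cN$ such that, for $|\lambda|<r$, the disk $D_\infty$ is attracted to $\infty$ by $f_\lambda$, and the branches $\varphi_i$ continue holomorphically to branches $\varphi_{i,\lambda}$ satisfying (S1) on $B$.

{\bf Step 1: the tree and its motion.} By (S2), there is a domain $T\Subset B\cap U$ containing $z_0$ and all the points $\varphi_i(z_0)$. Let $V\Subset U\setminus\{\infty\}$ be a domain containing $z_0$ and the annulus $R\leq|z|\leq2R$. Put
$$\cT_w=\bigcup_v\varphi_{wv}(T),\qquad\cT=V\cup\cT_\emptyset,$$
where $v$ runs over all finite words, including the empty one. These open sets are connected, because $\varphi_w(T)$ and $\varphi_{wi}(T)$ both contain $\varphi_{wi}(z_0)$. They are attracted to $\infty$ by $f_0$, and $\overline{\cT_w}\supset\varphi_w(X)$.

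Define $h_\lambda$ to be the identity outside $B$, and put $h_\lambda\circ\varphi_w=\varphi_{w,\lambda}$ on $\partial B$ for all words $w$. By (S1), this is a holomorphic motion over $\D(0,r)$. Extend it to $\Ch$. Then $h_\lambda(\varphi_w(B))=\varphi_{w,\lambda}(B)$. So $h_\lambda(X)$ is the limit set of the maps $\varphi_{i,\lambda}$, and
\begin{equation}\label{out}
\text{no point of $h_\lambda(X)$ is attracted to $\infty$ by $f_\lambda$.}
\end{equation}

We claim that, for all sufficiently small $s\in(0,r)$,
\begin{equation}\label{in}
\text{$h_\lambda(\cT)$ is attracted to $\infty$ by $f_\lambda$ whenever $|\lambda|<s$.}
\end{equation}
For $h_\lambda(V)$, this follows from continuity. Now let $z\in T$ and let $w$ be any word. The function
$$\lambda\mapsto\varphi_{w,\lambda}^{-1}\big(h_\lambda(\varphi_w(z))\big)$$
maps $\D(0,r)$ holomorphically into $B$, and it sends $0$ to $z$. By the Schwarz--Pick lemma, its values for $|\lambda|<s$ lie in a fixed compact subset of $B\cap U$, once $s$ is small independently of $z$ and $w$. This compact set is attracted to $\infty$ by $f_\lambda$ for small $\lambda$. Hence so is $h_\lambda(\varphi_w(z))$, and \eqref{in} follows. Fix such an $s$, and put $K=(r+s)/(r-s)$.

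{\bf Step 2: a path family of definite modulus.} Let $S$ be a continuum that meets every circle $|z|=\tau$ with $R<\tau<2R$. Let $\Gamma(S)$ be the family of paths $\gamma:[0,1]\to\C$ with $\gamma(0)\in S$, $\gamma([0,1))\subset\cT$ and $\gamma(1)\in X$.

\smallskip
{\bf Claim.} \emph{There is $m_0>0$, independent of $S$, with $\Mod\Gamma(S)\geq m_0$.}
\smallskip

Let $\rho\geq0$ be a Borel function with finite $L^2$ norm $\|\rho\|$. It suffices to construct a random rectifiable path in $\Gamma(S)$ whose expected $\rho$-length is at most $C\|\rho\|$, with $C$ independent of $\rho$ and $S$.

Let $y,y'$ be independent random points of a disk, with bounded densities. The density of $(1-\tau)y+\tau y'$ is bounded uniformly in $\tau\in[0,1]$. So the expected $\rho$-length of the segment $[y,y']$ is at most a constant times the $L^2$ norm of $\rho$ on the disk. Inserting further independent points along a chain of disks gives:
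\begin{itemize}
\item[$(*)$] Two independent random points with bounded densities, each supported in a disk contained in a domain $O$, can be joined by a random polygonal path in $O$, of bounded length and of expected $\rho$-length at most $C\|\rho\|_{L^2(O)}$.
\end{itemize}

By (S1), we can choose letters $i_1,i_2,\dots$ successively so that the words $w_n=i_1\cdots i_n$ satisfy
$$\iint_{\varphi_{w_n}(B)}\rho^2\leq2^{-n}\|\rho\|^2.$$
Let $Q\subset T\cap V$ be a disk about $z_0$ such that each $\varphi_i(Q)$ lies in a disk contained in $T$. Choose independent uniform points $y_0,y_1,\dots$ in $Q$, and an independent uniform point $y_*$ in a fixed disk inside $R<|z|<2R$.

Our path starts on $S$ and follows the circle $|z|=|y_*|$ to $y_*$. It then goes to $y_0$ inside $V$, as in $(*)$. These two legs have expected $\rho$-length at most $C\|\rho\|$. For $n=0,1,\dots$, it continues along the image under $\varphi_{w_n}$ of a path in $T$ from $y_n$ to $\varphi_{i_{n+1}}(y_{n+1})$, again given by $(*)$. Apply $(*)$ to the metric $(\rho\circ\varphi_{w_n})|\varphi_{w_n}'|$. It shows that this leg has expected $\rho$-length at most $C2^{-n/2}\|\rho\|$. The Euclidean lengths of the legs decay exponentially, and the path converges to a point of $X$. Summing over $n$ proves the claim.

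{\bf Step 3: one path lifts completely.} Let $0<\varepsilon<s/2$, and take $\lambda'\in W$ with $|\lambda'|<\varepsilon$. Choose $n$ with $|x_n(\lambda')|>2R$. Since $0\notin\Omega$, we have $|x_n(0)|<R$. Follow the segment from $\lambda'$ towards $0$ until $|x_n|$ first equals $R$. This gives a segment $I\subset\Omega$ that contains $\lambda'$, so $I\subset W$.

Put $g(\lambda)=h_\lambda^{-1}(x_n(\lambda))$. On $I$ we have $g=x_n$, so $S=g(I)$ is a continuum as in Step 2. By Lemma \ref{qr}, $g$ is $K$-quasiregular on $\D(0,s)$. Neither $K$ nor $m_0$ depends on $\varepsilon$ or $n$.

Lift each $\gamma\in\Gamma(S)$ under $g$, starting from a point of $I$. Suppose that every lift reaches the circle $|\lambda|=s/2$, and let $\Gamma'$ be the family of the lifts stopped at that moment. They all cross the annulus $\varepsilon<|\lambda|<s/2$, and every path in $\Gamma(S)$ has a subpath in $g(\Gamma')$. By \eqref{poletsky},
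$$m_0\leq\Mod\Gamma(S)\leq\Mod g(\Gamma')\leq\frac{2\pi K}{\log(s/2\varepsilon)}.$$
This fails for small $\varepsilon$. So for small $\varepsilon$, some $\gamma\in\Gamma(S)$ has a complete lift $\tilde\gamma:[0,1]\to\D(0,s/2)$ starting in $I$. By \eqref{in}, the connected set $\tilde\gamma([0,1))$ lies in $\Omega$, hence in $W$. By \eqref{out}, $\lambda_1=\tilde\gamma(1)$ is not in $\Omega$. Thus $\lambda_1\in\partial W$.

{\bf Step 4: a subtree lifts.} Put $\xi=g(\lambda_1)\in X$. There is a Jordan neighborhood $\Delta_0\Subset\D(0,s)$ of $\lambda_1$ on which $g=\xi+\chi^l$. Here $l\geq1$, and $\chi$ is a homeomorphism onto a round disk centered at $0$. Choose a word $w$ with $\xi\in\varphi_w(X)$ and $\varphi_w(\overline B)\subset g(\Delta_0)$.

The set $\cT\setminus\cT_w$ is contained in the union of $\overline V$, the sets $\varphi_v(\overline T)$ with $|v|<|w|$, and the sets $\varphi_v(\overline B)$ with $|v|=|w|$ and $v\neq w$. This compact union does not contain $\xi$. So there is $\tau<1$ with $\gamma(\tau)\in\cT_w$ and $\tilde\gamma(\tau)\in\Delta_0$.

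Let $O$ be the component of $g^{-1}(\cT_w)\cap\Delta_0$ that contains $\tilde\gamma(\tau)$. By \eqref{in}, $O\subset W$. Since $g:\Delta_0\to g(\Delta_0)$ is proper, we have $O\Subset\Delta_0$ and $g(O)=\cT_w$. Therefore $g(\overline O)\supset\varphi_w(X)$. By \eqref{out}, the points of $\overline O$ mapped into $X$ belong to $\partial W$. Hence
$$g(\partial W\cap\Delta_0)\supset\varphi_w(X).$$
As $g$ is locally H\"older with exponent $1/K$, we get $\Hdim(\partial W\cap\cN)\geq\Hdim(X)/K$. Letting $s\to0$ and varying the system proves (1).

For (2), note that a compact totally disconnected set does not separate $B$, and that there is a Jordan curve $\beta\subset B\cap U$ surrounding all the sets $\varphi_i(\overline B)$. So in Step 1 we may choose $T$ to contain $\beta$. The curve $\varphi_w(\beta)\subset\cT_w$ then surrounds $\xi$. By the normal form of $g$, its preimage in $\Delta_0$ is a single Jordan curve surrounding $\lambda_1$. This curve lies in $\Omega$ and meets $O$, so it lies in $W$. Let $\Delta$ be the domain that it bounds.
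\end{proof}

\section{Critical orbits}\label{critical}

In this section we prove Theorem \ref{orbit}. The statement is local, so we may conjugate by a holomorphic family of M\"obius maps and assume $\alpha(\lambda)=\infty$.

\subsection{One-dimensional families}\label{onedim}

Here part (1) is Proposition \ref{lift}(1). We keep the notation of \S\ref{transfer}, and assume that $a(\lambda)=c(\lambda)$ is critical and that $\partial W\neq\emptyset$.

The sequence $(x_n)$ is not normal near any point of $\partial W$. Indeed, a limit function would equal $\infty$ on an open set, hence identically, and the point would lie in $\Omega$. In particular, no two of the maps $x_n$ coincide. Therefore
\begin{equation}\label{countable}
\text{$c(\lambda)$ has a finite orbit for only countably many $\lambda$.}
\end{equation}

\begin{lemma}\label{round}
There are only countably many $\lambda\in\partial W$ for which $U_\lambda$ is a round disk or the complement of an arc.
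\end{lemma}

\begin{proof}
If $U_\lambda$ is a round disk, then $f_\lambda$ is conjugate to a Blaschke product. The opposite disk is also an attracting basin, and the common boundary contains no critical point. As $\lambda\notin\Omega$, the point $c(\lambda)$ is attracted to the second fixed point. This persists under perturbation, which contradicts $\lambda\in\overline W$.

If $U_\lambda$ is the complement of an arc, then this arc is the Julia set and contains $c(\lambda)$. The arc is completely invariant. Counting its branches shows that a preimage of an interior point is a noncritical interior point. So $c(\lambda)$ and both endpoints are mapped to endpoints. Now apply \eqref{countable}.
\end{proof}

\begin{lemma}\label{cantor}
Let $\lambda_0\in\partial W$, and suppose that $\Ch\setminus U_{\lambda_0}$ is totally disconnected. Then every neighborhood $\cN$ of $\lambda_0$ contains uncountably many $\lambda\in\partial W$ for which $\Ch\setminus U_\lambda$ is not totally disconnected.
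\end{lemma}

\begin{proof}
The domain $U_{\lambda_0}$ is the whole Fatou set, so it contains all the poles. Choose a domain $O\Subset U_{\lambda_0}$ containing all the poles, including $\infty$. Shrink $\cN$ so that, for $\lambda\in\cN$, the set $O$ is attracted to $\infty$ by $f_\lambda$, contains $f_\lambda^{-1}(\infty)$, and does not contain $c(\lambda)$. Thus $\lambda\in\cN$ lies in $\Omega$ if and only if $x_n(\lambda)\in O$ for some $n$. Let $\Delta\Subset\cN$ be given by Proposition \ref{lift}(2).

{\bf Step 1: $\Omega\cap\Delta\subset W$.} Otherwise some component $\Omega'$ of $\Omega$ meets $\Delta$ and is disjoint from $\partial\Delta$. Then $\Omega'\subset\Delta$, and every $x_n$ omits $O$ on $\partial\Omega'$. We show by induction that $x_n$ omits $O$ on $\Omega'$, which is absurd.

This holds for $n=0$. If it holds for $n-1$, then $x_n$ has no pole in $\Omega'$. If $x_n$ is constant, we are done by its boundary values. Otherwise $x_n(\Omega')\cap O$ is open and closed in the connected set $O$, and it misses $\infty$. So it is empty.

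{\bf Step 2: $c(\lambda_2)$ is periodic for some $\lambda_2\in\Delta$.} This is the usual application of Montel's theorem. Take $\lambda_1\in\Delta\cap\partial W$. The point $c(\lambda_1)$ is not a superattracting periodic point: it is not $\infty$, and any other attracting cycle would attract $c(\lambda)$ for all $\lambda$ near $\lambda_1$. So its backward orbit is infinite.

After a ramified change of local parameter, three distinct iterated preimages of $c(\lambda_1)$ continue holomorphically as iterated preimages of $c(\lambda)$. Since $(x_n)$ is not normal near $\lambda_1$, some $x_n$ with $n\geq1$ meets one of them at a parameter $\lambda_2\in\Delta$. Then $c(\lambda_2)\neq\infty$ is periodic, say of period $q$. For $\lambda$ near $\lambda_2$, the sequence $x_{qn}(\lambda)$ converges to a finite attracting periodic point. In particular, $\lambda_2\notin\overline\Omega$.

{\bf Step 3.} Let $W'$ be the component of $\Delta\setminus\overline\Omega$ that contains $\lambda_2$. By Step 1 and $\partial\Delta\subset W$, the uncountable set $\partial W'$ lies in $\partial W\cap\Delta$.

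On $W'$ the maps $x_n$ omit $O$. By Vitali's theorem, $x_{qn}$ converges on $W'$ to a holomorphic function $z(\lambda)\notin O$ with $f_\lambda^q(z(\lambda))=z(\lambda)$. An orbit can converge to a repelling cycle only by landing on it. By \eqref{countable}, the open set of parameters for which $z(\lambda)$ is repelling is therefore empty.

Passing to limits, we see that for every $\lambda\in\partial W'$ the map $f_\lambda$ has a non-repelling periodic point other than $\infty$. This point lies outside $U_\lambda$. By Lemma \ref{point}, the end containing it is not a single point.
\end{proof}

\begin{proof}[Proof of Theorem \ref{orbit}(2) in dimension one]
We may assume that $\cN$ is open. By Propositions \ref{growth} and \ref{lift}(1), the set $\partial W\cap\cN$ has positive dimension, so it is uncountable. Lemma \ref{cantor} then shows that it contains uncountably many $\lambda$ for which $\Ch\setminus U_\lambda$ is not totally disconnected. By Lemma \ref{round} and Proposition \ref{trichotomy}, one of them satisfies $\delta(U_\lambda)>1$. Apply Proposition \ref{lift}(1) at this parameter.
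\end{proof}

\subsection{Higher-dimensional families}

We use the following consequence of \cite[Theorem 7.7]{Mat}. Let $Y\subset\C^{e-1}\times\C$. If the slices $Y\cap(\{y\}\times\C)$ have dimension greater than $\tau\geq0$ for a set of $y$ of positive outer measure, then $\Hdim(Y)\geq2e-2+\tau$.

\begin{proof}[Proof of Theorem \ref{orbit}]
Put $e=\Cdim(\Lambda)\geq2$. We may assume that $\cN$ is a small coordinate ball centered at $\lambda_0$, over which three distinct repelling periodic points $p_1,p_2,p_3$ move holomorphically.

Take $\lambda'\in W\cap\cN$, and let $L$ be the complex line through $\lambda_0$ and $\lambda'$. On the disk $L\cap\cN$, the sequence $x_n(\lambda)=f_\lambda^n(a(\lambda))$ tends to $\infty$ near $\lambda'$ but not at $\lambda_0$. So it is not normal. By Montel's theorem, some equation $x_n=p_i$ has a solution in $L\cap\cN$. The equation does not hold at $\lambda'$. By Hurwitz's theorem, it has a solution in $L'\cap\cN$ for every line $L'$ that is parallel and sufficiently close to $L$.

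Such a disk $L'\cap\cN$ meets both $W$ and the complement of $\Omega$. So it contains a point of the relative boundary of $W\cap L'$, and this relative boundary lies in $\partial W$. The one-dimensional results therefore apply to an open set of parallel slices.

For (2), each of these slices of $\partial W\cap\cN$ has dimension greater than $1$. For some integer $j\geq1$, the slices of dimension greater than $1+1/j$ have positive outer measure. Hence $\Hdim(\partial W\cap\cN)\geq2e-1+1/j$.

For (1), fix an accessible system for $f_{\lambda_0}$, with limit set $X$, and let $0<\tau<\Hdim(X)$. Its continuation is an accessible system for all nearby $f_\lambda$, because compact connected subsets of $U$ containing $\infty$ remain in the immediate basin. Apply the motion in Step 1 of the proof of Proposition \ref{lift} along the lines through $\lambda_0$. It shows that the new limit set is the image of $X$ under a quasiconformal map whose dilatation tends to $1$ as $\lambda\to\lambda_0$. So we may assume from the start that $\delta(U_\lambda)>\tau$ on $\cN$. Then all the slices above have dimension greater than $\tau$, and $\Hdim(\partial W\cap\cN)\geq2e-2+\tau$. Taking the supremum over $\tau$ and $X$ completes the proof.
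\end{proof}

\section{Milnor's conjecture}\label{conjecture}

Let $\cH$ be a hyperbolic component in a holomorphic family $\cF$, and put $e=\Cdim(\cF)$. The number and the periods of the attracting cycles are locally constant on the hyperbolic locus. Let $p$ be a common multiple of these periods on $\cH$. A neutral boundary point belongs to $\mathcal E_p$, where
$$\mathcal E_q=\{\lambda\in\cF;\ \text{$f_\lambda^q$ has a fixed point whose multiplier has modulus $1$}\}.$$

\subsection{Proof of Theorem \ref{local}}

\begin{proof}
{\bf Step 1: the attracting cycles persist.} Shrink $\cN$ to an open set on which the attracting fixed points of $f_{\lambda_0}^p$ continue holomorphically as attracting fixed points $\alpha_1(\lambda),\dots,\alpha_m(\lambda)$ of $f_\lambda^p$. After shrinking again, these are all the attracting periodic points of $f_\lambda$ when $\lambda\in\cH\cap\cN$. Indeed, a sequence of other ones would accumulate at a non-repelling fixed point of $f_{\lambda_0}^p$. This point is attracting because $\lambda_0$ is not neutral. That contradicts the uniqueness of its continuation.

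{\bf Step 2: marking and resolution.} Consider the analytic subset of $\cF\times\Ch^{2d-2}$ formed by the points $(\lambda,c_1,\dots,c_{2d-2})$ for which the $c_j$ list the critical points of $f_\lambda$ with multiplicity. Choose an irreducible component that projects onto $\cF$, and resolve its singularities \cite{BM}. We obtain a complex manifold $\Lambda$ of dimension $e$ and a proper surjective holomorphic map $\pi:\Lambda\to\cF$. The critical points $c_j$ are holomorphic on $\Lambda$, and $\pi$ is a local biholomorphism outside a nowhere dense analytic set $\Sigma$.

Put $H=\pi^{-1}(\cH)$ and $N=\pi^{-1}(\cN)$. The set $H$ is open and closed in the hyperbolic locus of $\Lambda$, and $\pi(\partial H)\subset\partial\cH$. By properness, $\partial H\cap N\neq\emptyset$. Since $\Hdim(\Sigma)\leq2e-2$, it suffices to prove that $\Hdim(\partial H\cap N)>2e-1$.

{\bf Step 3: reduction to one critical point.} Let $\Omega_j$ be the open set of $\lambda\in N$ for which the orbit of $c_j(\lambda)$ under $f_\lambda^p$ converges to one of the points $\alpha_i(\lambda)$. By Step 1, $H\cap N\subset\bigcap_j\Omega_j$. This intersection consists of hyperbolic parameters, so it does not meet $\partial H$.

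Choose $\lambda_*\in\partial H\cap N$ lying in the largest possible number of the sets $\Omega_j$. Let $N_*\subset N$ be a ball about $\lambda_*$ contained in all of those sets, and choose $j$ with $\lambda_*\notin\Omega_j$. By maximality, $\partial H\cap N_*$ is disjoint from $\Omega_j$. Therefore $H\cap N_*$ is a union of components of $\Omega_j\cap N_*$.

Split $H\cap N_*$ into finitely many open sets $W_i$, according to the point $\alpha_i$ that attracts $c_j$. Then $\lambda_*\in\partial W_i$ for some $i$, and $\partial W_i\cap N_*\subset\partial H$. The point $c_j(\lambda)$ is critical for $f_\lambda^p$. So Theorem \ref{orbit}(2) applies to the family $(f_\lambda^p)$ over $N_*$, and gives $\Hdim(\partial H\cap N_*)>2e-1$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

\begin{proof}
(1) Some map on $\partial\cH$ has no indifferent cycle, so it is not neutral. Theorem \ref{local} gives $\Hdim(\partial\cH)>2e-1$.

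The closed set $\partial\cH$ has empty interior. So its part in the smooth locus of $\cF$ has topological dimension at most $2e-1$. The singular locus has topological dimension at most $2e-2$. By the countable sum theorem, $\topdim(\partial\cH)\leq2e-1$; see \cite[Chapters III and IV]{HW}.

(2) Each $\mathcal E_q$ is closed and disjoint from $\cH$, and it is semi-algebraic by the Tarski--Seidenberg theorem. We claim that it has empty interior.

The multipliers of the fixed points of $f_\lambda^q$ are the roots of a monic polynomial $\Pi_\lambda$ whose coefficients are holomorphic on $\cF$. Suppose that $\mathcal E_q$ has an interior point. On a smaller open set in the smooth locus, the roots are holomorphic functions. By Baire's theorem, one of them has modulus $1$ on an open set, so it is a constant $\omega$ with $|\omega|=1$. By irreducibility, $\Pi_\lambda(\omega)=0$ on all of $\cF$. This is impossible on $\cH$, and the claim follows.

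Consequently $\Hdim(\mathcal E_q)\leq2e-1$ for every $q$. If $\cH$ is exceptional, then $\partial\cH\subset\bigcup_q\mathcal E_q$, so $\Hdim(\partial\cH)\leq2e-1$. By Theorem \ref{local}, every boundary point is neutral, and hence $\partial\cH\subset\mathcal E_p$. Thus $\cH$ is a connected component of the semi-algebraic set $\cF\setminus\mathcal E_p$. Connected components and boundaries of semi-algebraic sets are semi-algebraic, which completes the proof.
\end{proof}

\end{document}
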